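\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bfP}{\mathbf{P}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\mcC}{\mathcal{C}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\nconn}{\nleftrightarrow}
\newcommand{\mb}{\overline{m}}

\title[Box crossing and mass gap in dimension three]{A maximum principle for ferromagnets: box crossing and mass gap for $\Phi^4_3$ at infinite coupling}
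\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a maximum principle for the Ising ferromagnet on an arbitrary graph. If the magnetization is bounded by a potential of the zero-field two-point function on a separating set $U$, then the same bound holds beyond $U$, up to a factor $8\log(4|U|)$. We apply it to the critical Ising model on $\bbZ^3$, which is the lattice $\Phi^4_3$ measure at infinite bare coupling. Assuming only that the exponent $\eta$ exists, we show that the mass generated by a magnetic field $h$ is $h^{2/(5-\eta)+o(1)}$ and that an interface of size $n$ costs a free energy $n^{o(1)}$. Assuming that the two-point function is regular and that one-arm hyperscaling holds up to constants, we remove the logarithm. This gives the box crossing (Russo--Seymour--Welsh) property in dimension three, a bound on the influence of boundary conditions that is uniform in the scale, and non-Gaussian reflection positive continuum limits with a mass gap. Given regularity, hyperscaling is also necessary for the uniform bound.
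\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

On a finite part of the cubic lattice, the $\Phi^4$ measure with bare coupling $\lambda$ is proportional to
\[
\exp\Big(\beta\sum_{x\sim y}\sigma_x\sigma_y+h\sum_x\sigma_x-\lambda\sum_x(\sigma_x^2-1)^2\Big)\prod_x \mathrm{d}\sigma_x .
\]
Letting $\lambda$ go to $0$ with the mesh, and tuning $\beta$, produces the continuum $\Phi^4_3$ measure. Letting $\lambda$ go to infinity produces the Ising model. At the critical point the two models are expected to have the same behaviour at large distances, described by the Wilson--Fisher fixed point. No small parameter is available in that regime.

The short distance problem for $\Phi^4_3$ is well understood. It was solved on flat space by Glimm \& Jaffe \cite{GJ73}, and on every closed Riemannian $3$-manifold by Bailleul, Dang, Ferdinand \& T\^o \cite{BDFT}. The latter work rests on a bound that is uniform in the initial condition of a dynamics, and it insists on locality: the counterterms do not depend on the manifold, and the spatial Markov property and gluing are put forward as the next questions. These were obtained on flat cylinders by Barashkov \& Gunaratnam \cite{BG}. The mass gap, which \cite{BDFT} mentions among the goals of the constructive programme, is known above the critical temperature; see Peroni \& Weber \cite{PW} and the references there.

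These results give no estimate that stays uniform at the critical point when the size of the system goes to infinity. By scaling, this is also the limit of large coupling on a fixed manifold. We study the following two questions in this regime, for the Ising model.
\begin{itemize}
\item[--] \textsl{Locality.} Is the law of the critical field in a box independent of the surrounding space, up to a density that is bounded uniformly in the size of the box?
\item[--] \textsl{Mass gap.} Does a small magnetic field create a mass of the order predicted by scaling, so that the gap survives in the continuum limit?
\end{itemize}

\subsection{Boundary conditions, mass gap and a maximum principle}

Our answers come from one inequality, which involves no geometry. A \textsl{ferromagnet} is a finite graph $H$ with vertex set $V$ and positive couplings $J_e$ on its edges. Write $G_H(x,z)=\langle\sigma_x\sigma_z\rangle_H$ for the two-point function of the associated Ising model in zero field, and $G_H\nu(x)=\sum_zG_H(x,z)\nu(z)$.

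\begin{thm}\label{ThmMax}
Let $H$ be a ferromagnet, let $h,\nu:V\to[0,\infty)$ and let $x\in V$. Let $U\subset V$ be a non-empty set that meets every path from $x$ to the support of $h$. If the magnetization in the field $h$ satisfies $\langle\sigma_z\rangle_{H,h}\leqslant G_H\nu(z)$ for all $z\in U$, then
\[
\langle\sigma_x\rangle_{H,h}\leqslant 8\log(4|U|)\;G_H\nu(x).
\]
\end{thm}

The constant depends neither on the couplings nor on the strength of the field. In particular plus boundary conditions are covered.

From now on $\beta=\beta_c$ is the critical inverse temperature of the Ising model on $\bbZ^3$, and $\langle\cdot\rangle_h$ is its Gibbs state in the uniform field $h\geqslant0$. This state is unique, also for $h=0$ \cite{ADS}. With $\Lambda_n=[-n,n]^3\cap\bbZ^3$ set
\[
G(x)=\langle\sigma_0\sigma_x\rangle_0,\qquad g(n)=G(ne_1),\qquad \chi(n)=\sum_{x\in\Lambda_n}G(x),\qquad M(h)=\langle\sigma_0\rangle_h ,
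\]
and let $\pi(n)$ be the magnetization at the origin when the spins of $\partial\Lambda_n$ are fixed to $+1$. The two quantities that we want to estimate are
\[
F(n)=\log\frac{Z^{++}_n}{Z^{+-}_n},\qquad\qquad \mass(h)=-\lim_{n\to\infty}\frac1n\log\langle\sigma_0;\sigma_{ne_1}\rangle_h .
\]
Here $Z_n^{+\pm}$ is the partition function of the annulus between $\partial\Lambda_n$ and $\partial\Lambda_{2n}$, with spins $+$ on the inner boundary and $\pm$ on the outer one. So $F(n)$ is the cost of an interface, and trivially $F(n)\leqslant Cn^2$.

\begin{thm}\label{ThmExponents}
Assume that the exponent $\eta$ exists, that is $g(n)=n^{-1-\eta+o(1)}$. Then
\[
F(n)=n^{o(1)}\quad(n\to\infty),\qquad\qquad \mass(h)=h^{\frac{2}{5-\eta}+o(1)}\quad(h\to0).
\]
\end{thm}

A continuum limit requires estimates up to constants. We obtain them under the following two conditions, which are asked to hold for some constant $A$ and all $n\geqslant1$:
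\begin{align}
\chi(n)&\leqslant A\,n^3g(n),\tag{Reg}\label{Reg}\\
\pi(n)^2&\leqslant A\,g(n).\tag{Hyp}\label{Hyp}
\end{align}
The first one is a regularity condition, satisfied for instance if $g(n)\asymp n^{-1-\eta}$. The second one is one-arm hyperscaling, the converse of the elementary inequality $g(2n)\leqslant\pi(n)^2$. If $\eta$ exists, both are known to hold with $A$ replaced by $n^{o(1)}$; see \eqref{EqKnown} below. Denote by $\phi^\xi_{\Lambda_n}$ the critical FK-Ising measure on $\Lambda_n$ with boundary condition $\xi$, where $\xi=0$ is free and $\xi=1$ is wired.

\begin{thm}\label{ThmRSW}
Assume \eqref{Reg}. Then $F$ is bounded if and only if \eqref{Hyp} holds. In that case there is a constant $c>0$ such that the following holds for all $n\geqslant1$.
\begin{enumerate}
\item[(a)] The laws of $(\sigma_x)_{x\in\Lambda_n}$ under any two spin boundary conditions on $\partial\Lambda_{2n}$ have a relative density between $c$ and $1/c$.
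\item[(b)] For every boundary condition $\xi$ one has $\;c\leqslant\phi^\xi_{\Lambda_{4n}}[\Lambda_n\conn\partial\Lambda_{2n}]\leqslant1-c$.
\item[(c)] For $1\leqslant r<n$ one has $\;\pi(n)\leqslant\pi(r)\,\phi^1_{\Lambda_n}[\Lambda_r\conn\partial\Lambda_n]\leqslant \pi(n)/c$.
\end{enumerate}
\end{thm}

Item (b) is the box crossing property. Item (a) is the locality asked for above. It applies to any discretized $3$-manifold that contains a copy of $\Lambda_{2n}$, whatever its topology and whatever the interaction outside that box.

Let $R=R(h)$ be the smallest integer $n\geqslant1$ such that $hn^3g(n)^{1/2}\geqslant1$, and define a random distribution on $\bbR^3$ by
\[
\Phi_h=h\sum_{x\in\bbZ^3}\sigma_x\,\delta_{x/R},\qquad \sigma\sim\langle\cdot\rangle_h .
\]

\begin{thm}\label{ThmField}
Assume \eqref{Reg} and \eqref{Hyp}. Then $\mass(h)\asymp1/R(h)$ as $h\to0$, and the laws of the $\Phi_h$ are tight in $\mathcal S'(\bbR^3)$. Every limit point is translation invariant, reflection positive across the coordinate planes and non-Gaussian, and it has exponential moments. Its Osterwalder--Schrader Hamiltonian has a unique vacuum and a mass gap.
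\end{thm}

Earlier work on these questions falls into three groups.
\begin{itemize}
\item[--] \textsl{Dimension two.} Box crossing was proved by Duminil-Copin, Hongler \& Nolin \cite{DHN}. The estimate $\mass(h)\asymp h^{8/15}$ is due to Camia, Jiang \& Newman \cite{CJN}, with other proofs by Klausen \& Raoufi \cite{KR} and Jiang \& Klausen \cite{JK}. All these proofs use planarity.
\item[--] \textsl{Dimension four and above.} The one-arm exponents were computed by van Engelenburg, Garban, Panis \& Severo \cite{vEGPS}, and the near-critical mass was studied by Panis \cite{Panis}. For $d>4$ one has $\pi(n)\asymp1/n$, so hyperscaling fails.
\item[--] \textsl{Dimension three.} The positivity of $\mass(h)$ goes back to Lebowitz \& Penrose \cite{LP}. Duminil-Copin \& Panis \cite{DCP} proved that $\eta\leqslant1/2$ if $\eta$ exists, and polynomial one-arm decay was obtained in \cite{Poly}. The closest work to ours is \cite{Scaling}. It proves that if $\eta$ exists, then
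\begin{equation}\label{EqKnown}
\pi(n)=n^{-\frac{1+\eta}{2}+o(1)},
\end{equation}
together with the corresponding relations for the free one-arm exponent and the critical isotherm. It also has results under a bound on the bubble diagram. We only use \eqref{EqKnown}, and only for Theorem \ref{ThmExponents}.
\end{itemize}
For Bernoulli percolation, Borgs, Chayes, Kesten \& Spencer \cite{BCKS} derived hyperscaling from crossing estimates. Theorem \ref{ThmRSW} goes in the opposite direction. The difficulty is that hyperscaling describes what is seen from a typical vertex. It does not exclude long connections that are so thin that a typical vertex, or a weak field, does not notice them. Such connections would make $F$ large and $\mass$ small. To our knowledge Theorems \ref{ThmMax}--\ref{ThmField} are new.

Our tools have the following origins. The exploration of Section \ref{SectionMax} is Aizenman's backbone \cite{Aiz}, whose Markov property was used in \cite{KR} for the planar mass gap. Conditioning on the clusters of a double current is a technique of \cite{Aiz,AF}, and we use a second moment bound of Aizenman \& Duminil-Copin \cite{ADC}. Theorem \ref{ThmMax} is close in spirit to the gluing inequality conjectured by Kozma \& Nitzan \cite{KN}, which is now a theorem for percolation and for random-cluster models, see \cite{BR,JLS}. We do not use that inequality. The new ingredients are a John--Nirenberg type estimate on the correlation that the backbone destroys, and the induction on scales of Section \ref{SectionLog}.

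\medskip

$\bullet$ \textit{What is not proved here.}
\begin{enumerate}
\item Theorem \ref{ThmMax} is unconditional, and Theorems \ref{ThmExponents}--\ref{ThmField} are not. We prove neither the existence of $\eta$ nor \eqref{Reg} and \eqref{Hyp}.
\item We only treat the case $\lambda=\infty$ on a flat lattice. Estimates that are uniform in the coupling for the continuum measure of \cite{BDFT} remain to be found.
\item We do not prove that the limit in Theorem \ref{ThmField} is unique or rotation invariant.
\item We do not know whether the logarithm in Theorem \ref{ThmMax} is needed on general graphs.
\end{enumerate}

\subsection{Organization of the document}

Theorem \ref{ThmMax} is proved in Section \ref{SectionMax}. We also give there a local version of it on the cubic lattice, and state in Theorem \ref{ThmNoLog} that this version holds without the logarithm under \eqref{Reg} and \eqref{Hyp}. Taking that statement for granted, we study the mass gap in Section \ref{SectionMass} and the boundary conditions in Section \ref{SectionBoundary}. Theorem \ref{ThmNoLog} is proved in Section \ref{SectionLog}. Appendix \ref{Appendix} collects the classical facts that we need.

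\medskip

\noindent\textbf{Reading guide --} Theorems \ref{ThmMax} and \ref{ThmExponents} do not depend on Section \ref{SectionLog}.

\medskip

\noindent\textbf{Notations --} We write $|\cdot|$ for the sup norm, $\Lambda_n(z)=z+\Lambda_n$ and $\partial\Lambda_n=\{|x|=n\}$. Ferromagnets may have multiple edges. For a set $k$ of vertices, $H\setminus k$ is obtained from $H$ by deleting all the edges that meet $k$. \textsl{Collapsing} a set means identifying its vertices. Random current measures are denoted by $\bfP$, see Appendix \ref{Appendix}. The positive constants $c,C$ may change from line to line. They depend at most on $A$ unless stated otherwise.

\section{A maximum principle for ferromagnets}\label{SectionMax}

In this section $H$ is a ferromagnet with a distinguished vertex $y$, the \textsl{target}. Conditionally on $\sigma_y=+1$ the edges at $y$ act as a magnetic field, and $G_H(\cdot,y)$ is the corresponding magnetization. The symbol $H^\circ$ stands either for $H$ or for $H\setminus y$. The same choice is made for all the subgraphs of $H$.

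\subsection{The exploration}

Fix an order on the edges in which the edges at $y$ come first. A \textsl{state} is a pair $(H,v)$ made of a ferromagnet and a vertex, called the \textsl{tip}. Let $e=vw$ be the first edge of $H$ at $v$, and let $H'$ be $H$ without $e$. Expanding $e^{J_e\sigma_v\sigma_w}$ gives, for every vertex $u$,
\begin{equation}\label{EqStep}
G_H(v,u)=\omega\,G_{H'}(v,u)+\omega\tanh(J_e)\,G_{H'}(w,u),\qquad \omega=\frac1{1+\tanh(J_e)G_{H'}(v,w)} .
\end{equation}
We call $(H,v)\to(H',v)$ a step of weight $\omega$, and $(H,v)\to(H',w)$ a step of weight $\omega\tanh J_e$. The weight of a trajectory is the product of the weights of its steps. By the Griffiths inequality $\omega$ increases when the edges at $y$ are deleted. So for $v,u\neq y$ we also have
\begin{equation}\label{EqStepSuper}
G_{H^\circ}(v,u)\geqslant\omega\,G_{H'^\circ}(v,u)+\omega\tanh(J_e)\,G_{H'^\circ}(w,u).
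\end{equation}
(If $H^\circ=H\setminus y$ and $w=y$, the last term vanishes and the inequality only says that $\omega\leqslant1$.)

Suppose that $G_H(x,y)>0$. Dividing \eqref{EqStep} with $u=y$ by its left hand side defines the transition probabilities of a Markov chain $(H_k,v_k)_{k\geqslant0}$. We start it from $(H,x)$, freeze it when $v_k=y$, and denote its law by $\bbP^x_H$ and its filtration by $(\mcF_k)$. Each step deletes an edge and keeps $G_{H_k}(v_k,y)$ positive, so the tip does reach $y$. Two properties of this \textsl{exploration} matter.
\begin{itemize}
\item[--] The graph $H_{k+1}$ is $\mcF_k$-measurable.
\item[--] For $u\neq y$ the ratio $G_{H_k^\circ}(v_k,u)/G_{H_k}(v_k,y)$ is a supermartingale, by \eqref{EqStepSuper}.
\end{itemize}
The exploration can be read off a current $\bfn$ with law $\bfP_H^{xy}$: the tip crosses the edge $e$ if and only if $\bfn_e$ is odd. Indeed, summing over the even and the odd values of $\bfn_e$ gives the two terms of \eqref{EqStep}.

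Deleting edges lowers the correlation between other vertices. The next lemma bounds this effect by the supermartingale above.

\begin{lem}\label{LemShadow}
For all $x,z,u\neq y$ with $G_H(x,y)>0$ one has
\[
\bbE^x_H\big[G_{H^\circ}(z,u)-G_{H^\circ_\infty}(z,u)\big]\leqslant\frac{G_{H^\circ}(x,u)}{G_H(x,y)}\;G_H(z,y).
\]
\end{lem}

\begin{proof}
We may assume that $z\neq u$ and $G_{H^\circ}(z,u)>0$. Let $\bfn_1\sim\bfP^{xy}_H$ drive the exploration and let $\bfn_2\sim\bfP^{zu}_{H^\circ}$ be independent of $\bfn_1$. For a fixed subgraph $H'$ of $H^\circ$, the switching lemma \eqref{EqSwitch} gives
\[
G_{H'}(z,u)\geqslant G_{H^\circ}(z,u)\;\bfP^{zu}_{H^\circ}\big[z\conn u\text{ in }\bfn_2|_{H'}\big].
\]
Take $H'=H^\circ_\infty$. If this connection fails, then $z$ is connected in $\bfn_2$ to a deleted edge, hence to a tip other than $y$. That tip is connected to $x$ in $\bfn_1|_{H^\circ}$. So the expectation in the statement is at most
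\[
G_{H^\circ}(z,u)\;\bfP^{xy}_H\otimes\bfP^{zu}_{H^\circ}\big[x\conn z\text{ in }(\bfn_1+\bfn_2)|_{H^\circ}\big].
\]
Switching between $x$ and $z$ turns the sources into $zy$ on $H$ and $xu$ on $H^\circ$. Bounding the resulting probability by $1$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{ThmMax}}

We prove a slightly more general statement.

\begin{prop}\label{PropHit}
Let $U\subset V\setminus\{y\}$ and $\nu:V\setminus\{y\}\to[0,\infty)$ be such that $G_H(\cdot,y)\leqslant G_{H^\circ}\nu$ on $U$. Then for all $0<\eps\leqslant1/2$
\[
\bbP^x_H[\text{the tip visits }U]\leqslant\frac{G_{H^\circ}\nu(x)}{\eps\,G_H(x,y)}+2|U|\,e^{-1/(4\eps)} .
\]
\end{prop}

\begin{proof}
Set $\psi_k=G_{H_k^\circ}\nu$ and $\varrho_k=\psi_k(v_k)/G_{H_k}(v_k,y)$, and let $T$ be the first time at which $\varrho_k>\eps$. As $\varrho$ is a non-negative supermartingale, $\bbP[T<\infty]\leqslant\varrho_0/\eps$.

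A vertex $z\in U$ with $\psi_0(z)=0$ is not connected to $y$, so it is never visited. For the other $z\in U$ set
\[
D_k(z)=1-\frac{\psi_{k\wedge T}(z)}{\psi_0(z)} .
\]
If $T=\infty$ and $v_k=z$, then $\psi_k(z)\leqslant\eps\,G_H(z,y)\leqslant\eps\,\psi_0(z)$, so $D_\infty(z)\geqslant1/2$. It therefore suffices to show that $\bbP[D_\infty(z)\geqslant1/2]\leqslant2e^{-1/(4\eps)}$ for each $z$.

The process $D=D(z)$ is non-decreasing and $D_{k+1}$ is $\mcF_k$-measurable. Set $X_k=D_\infty-D_k$. It vanishes if $T\leqslant k$ or $v_k=y$. Otherwise Lemma \ref{LemShadow}, applied to the state $(H_k,v_k)$, gives
\[
\bbE[X_k\,|\,\mcF_k]\leqslant\varrho_k\,\frac{G_H(z,y)}{\psi_0(z)}\leqslant\eps .
\]
We conclude with the classical energy inequality for predictable increasing processes \cite[Chapter VI]{DM}. For $j\geqslant1$ one has
\[
X_k^j=\sum_{i\geqslant k}\big(X_i^j-X_{i+1}^j\big)\leqslant j\sum_{i\geqslant k}(D_{i+1}-D_i)\,X_i^{j-1}.
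\]
Conditioning the $i$-th term on $\mcF_i$ shows by induction on $j$ that $\bbE[X_k^j|\mcF_k]\leqslant j!\,\eps^j$. Hence $\bbE[e^{D_\infty/(2\eps)}]\leqslant2$, and the Markov inequality gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMax}]
Add to $H$ a vertex $y$, joined to each $z$ in the support of $h$ by an edge of coupling $h(z)$. Apply Proposition \ref{PropHit} to the enlarged graph, with the choice of $\circ$ that deletes the edges at $y$. We may assume that $\langle\sigma_x\rangle_{H,h}>0$. The tip then visits $U$ almost surely, and the choice $\eps^{-1}=4\log(4|U|)$ gives the result.
\end{proof}

\subsection{The local form on the cubic lattice}

We say that $H$ is \textsl{cubic on} $\Lambda_\ell(z)$ if $\Lambda_\ell(z)\subset V\setminus\{y\}$ and if the edges of $H$ that meet $\Lambda_{\ell-1}(z)$ are the corresponding edges of $\bbZ^3$, with coupling $\beta_c$, and possibly some edges to $y$. The rest of the graph is arbitrary. When the tip starts outside $\Lambda_\ell(z)$, this property persists up to and including its first visit to that box.

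For integers $1\leqslant s<\ell$ set $p=\frac14(3\ell/s)^{-3}$.

\begin{defn}\label{DefTheta}
We denote by $\Theta(s,\ell)$ the smallest constant with the following property. Suppose that $H$ is cubic on $\Lambda_\ell$, that $G_H(\cdot,y)\leqslant\mb$ on $\Lambda_\ell$ for some number $\mb\leqslant g(s)^{1/2}$, and that $x\notin\Lambda_{\ell-1}$. If
\[
\bbP^x_H[\text{the tip visits }\Lambda_s]\geqslant p,
\]
then $G_H(x,y)\leqslant\Theta(s,\ell)\,\mb\;G_H(x,u)$ for all $u\in\Lambda_s$.
\end{defn}

\begin{cor}\label{CorLog}
If $g(6s)>\pi(\ell-s)^2$ then
\[
\Theta(s,\ell)\leqslant\frac{8\log(4|\Lambda_s|/p)}{p\,\big(g(6s)-\pi(\ell-s)^2\big)} .
\]
\end{cor}

\begin{proof}
Let $g_*=g(6s)-\pi(\ell-s)^2$. By Lemma \ref{LemBox} and \eqref{EqMMS} we have $G_H(z,u)\geqslant g_*$ for $z,u\in\Lambda_s$. Apply Proposition \ref{PropHit} with $H^\circ=H$, $U=\Lambda_s$, $\nu=(\mb/g_*)\delta_u$ and $\eps^{-1}=4\log(4|\Lambda_s|/p)$.
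\end{proof}

The proof of the following improvement is postponed to Section \ref{SectionLog}.

\begin{thm}\label{ThmNoLog}
Assume \eqref{Reg} and \eqref{Hyp}. There are an integer $K\geqslant4$ and a constant $\kappa$ such that $\Theta(n,Kn)\leqslant\kappa/g(n)$ for all $n\geqslant1$.
\end{thm}

We now put these estimates in the form used in the next two sections. The \textsl{blocks} are the boxes $b=\Lambda_s(z_b)$ with $z_b\in(2s+1)\bbZ^3$. They partition $\bbZ^3$. We write $b^+=\Lambda_\ell(z_b)$, and $b'\sim b$ if $b'$ meets $b^+$. This relation is symmetric and implies $|z_b-z_{b'}|\leqslant2\ell$. Each block has at most $(3\ell/s)^3=1/(4p)$ neighbours.

For $u\neq y$ let $\Gamma_H(x,u)$ be the total weight of the trajectories from $(H,x)$ that are stopped at their first visit to $u$ and do not visit $y$. Iterate \eqref{EqStep} and \eqref{EqStepSuper} until the tip is $u$, or $y$, or an isolated vertex. The trajectories that end at $y$ have total weight at most $G_H(x,y)$, so
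\begin{equation}\label{EqGamma}
G_H(x,u)-G_H(x,y)\,G_H(u,y)\leqslant\Gamma_H(x,u)\leqslant G_{H\setminus y}(x,u).
\end{equation}
We say that the pair $(s,\ell)$ is \textsl{adapted to} a number $\mb$ if
\[
\mb^2\leqslant g(s)\qquad\text{and}\qquad\Theta(s,\ell)\,\mb^2\leqslant1/2 .
\]

\begin{lem}\label{LemBlock}
Let $(s,\ell)$ be adapted to $\mb$, and write $P(b)$ for the $\bbP^x_H$-probability that the tip visits $b$. Suppose that $H$ is cubic on $b^+$, that $G_H(\cdot,y)\leqslant\mb$ on $b^+$ and that $x\notin b^+$. Then for every $u\in b$
\[
P(b)\leqslant2\,\Theta(s,\ell)\,\mb\;\frac{\Gamma_H(x,u)}{G_H(x,y)}+p\sum_{b'\sim b}P(b') .
\]
\end{lem}

\begin{proof}
Let $(H',v)$ be the state at the first visit to $b^+$, and let $P'$ be the conditional probability of visiting $b$ later. Write $\Theta=\Theta(s,\ell)$. If $P'\geqslant p$, then Definition \ref{DefTheta} and \eqref{EqGamma} give
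\[
G_{H'}(v,y)\leqslant\Theta\,\mb\,\Gamma_{H'}(v,u)+\Theta\,\mb^2\,G_{H'}(v,y),
\]
and the last term can be absorbed. So in all cases
\[
P'\leqslant p+2\,\Theta\,\mb\,\frac{\Gamma_{H'}(v,u)}{G_{H'}(v,y)} .
\]
Take the expectation on the event that $b^+$ is visited. The probability of a trajectory that ends at $(H',v)$ is its weight times $G_{H'}(v,y)/G_H(x,y)$. Hence the expectation of the last ratio is at most $\Gamma_H(x,u)/G_H(x,y)$.
\end{proof}

\begin{lem}\label{LemScales}
\begin{enumerate}
\item[(a)] Assume \eqref{Reg} and \eqref{Hyp}, and let $B\geqslant1$. If $\delta>0$ is small enough, depending on $A$ and $B$, then for all $n\geqslant1/\delta$ the pair $s=\lfloor\delta n\rfloor$, $\ell=Ks$ is adapted to $B\pi(n)$.
\item[(b)] Assume that $\eta$ exists, set $\Delta=(1+\eta)/2$ and fix $0<\eps<1/4$. For $s=\lfloor n^{1-4\eps}\rfloor$ and $\ell=\lceil s^{1+\eps}\rceil$ one has $\Theta(s,\ell)\leqslant s^{2\Delta+3\eps+o(1)}$. If $\mb_n\leqslant n^{-\Delta+o(1)}$, then $(s,\ell)$ is adapted to $\mb_n$ for $n$ large.
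\end{enumerate}
\end{lem}

\begin{proof}
(a) By Lemma \ref{LemReg} we have $\pi(n)^2\leqslant C\delta\,g(s)$. The claim follows from Theorem \ref{ThmNoLog}.

(b) By \eqref{EqKnown} we have $\pi(\ell-s)^2=o(g(6s))$, so Corollary \ref{CorLog} gives the bound on $\Theta$. As $\Delta\geqslant1/2$ by \eqref{EqMMS}, we have $(1-4\eps)(2\Delta+3\eps)-2\Delta\leqslant-\eps$. Hence $\Theta\,\mb_n^2\to0$, and clearly $\mb_n^2/g(s)\to0$.
\end{proof}

\section{Mass gap}\label{SectionMass}

We prove in this section the second half of Theorem \ref{ThmExponents}, and Theorem \ref{ThmField}. Write $G_h(x)=\langle\sigma_0;\sigma_x\rangle_h$.

\subsection{Exponential decay}

The following estimate needs no assumption on the critical state.

\begin{prop}\label{PropDecay}
Let $0<h\leqslant1$ and let $(s,\ell)$ be adapted to $2M(h)$. Set $Q=2\,\Theta(s,\ell)M(h)/(hs^3)$. Then for all $k\geqslant0$
\[
\sum_{|u|>(4k+1)\ell}G_h(u)\leqslant C\,(Q+1)\Big(\frac\ell s\Big)^3\,\frac{M(h)}h\,\exp\Big(-\frac{3k}{4(Q+1)}\Big).
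\]
In particular $\mass(h)\geqslant\dfrac{3}{16\,\ell\,(Q+1)}$.
\end{prop}

\begin{proof}
Let $H$ be a large torus, whose period is a multiple of $2s+1$, together with a vertex $y$ joined to each site with coupling $h$. The torus states converge to $\langle\cdot\rangle_h$, so we may assume that $G_H(\cdot,y)\leqslant\mb=2M(h)$ on the torus. Run the exploration from $x=0$ and let $X$ be the last tip before $y$.

At the first visit to a site $u$ the edge $uy$ is examined first, and crossing it has weight at least $\tanh h/(1+\tanh h)\geqslant h/3$. Therefore
\begin{equation}\label{EqExit}
\frac{\Gamma_H(0,u)}{G_H(0,y)}\leqslant\frac3h\;\bbP[X=u].
\end{equation}
Averaging Lemma \ref{LemBlock} over $u\in b$ gives, whenever $0\notin b^+$,
\[
P(b)\leqslant Q\;\bbP[X\in b]+p\sum_{b'\sim b}P(b').
\]
Let $T_k$ be the sum of $P(b)$ over the blocks with $|z_b|>4k\ell$, and sum the last inequality over these blocks, for $k\geqslant1$. If $X$ lies in one of them, the tip has visited a site of norm $4k\ell-2\ell$. That site belongs to a block counted in $T_{k-1}-T_k$. So
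\[
T_k\leqslant Q\,(T_{k-1}-T_k)+\tfrac14T_{k-1},\qquad\text{that is}\qquad T_k\leqslant\Big(1-\frac3{4(Q+1)}\Big)T_{k-1}.
\]
The difference $T_0-T_1$ involves at most $(5\ell/s)^3$ blocks, so the case $k=1$ gives $T_0\leqslant\frac43(Q+1)(5\ell/s)^3$. By \eqref{EqGamma} and \eqref{EqExit}, the truncated two-point function of the torus, summed over $|u|>(4k+1)\ell$, is at most $3\mb\,T_k/h$. It remains to let the period go to infinity.
\end{proof}

We need two more classical facts. First, the Griffiths and GHS inequalities give, for all $x$ and all $n\geqslant1$,
\begin{equation}\label{EqField}
G(x)-M(h)^2\leqslant G_h(x)\leqslant G(x),\qquad\qquad M(h)\leqslant\pi(n)+h\chi(n).
\end{equation}
Second, by reflection positivity $G_h(ne_1)=\int_{[0,1]}t^n\,\mathrm d\mu(t)$ for some positive measure $\mu$. So the limit defining $\mass(h)$ exists, and
\begin{equation}\label{EqSpectral}
G_h\big((n+n')e_1\big)\leqslant e^{-n\,\mass(h)}\,G_h(n'e_1)\qquad(n,n'\geqslant0).
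\end{equation}

\begin{proof}[Proof of the estimate on $\mass$ in Theorem \ref{ThmExponents}]
We have $1/2\leqslant\Delta\leqslant1$ by \eqref{EqMMS}. Hence $\chi(n)=n^{3-2\Delta+o(1)}$ and $h=R^{\Delta-3+o(1)}$, that is $R=h^{-2/(5-\eta)+o(1)}$. By \eqref{EqField} and \eqref{EqKnown} we have $M(h)\leqslant R^{-\Delta+o(1)}$. Take $(s,\ell)$ as in Lemma \ref{LemScales}(b) with $n=R$. This pair is adapted to $2M(h)$ for $h$ small, and it satisfies $\ell\leqslant R$ and $Q\leqslant R^{15\eps+o(1)}$. Proposition \ref{PropDecay} gives $\mass(h)\geqslant R^{-1-15\eps+o(1)}$.

Conversely $G_h(se_1)\geqslant g(s)-M(h)^2\geqslant g(s)/2$. So \eqref{EqSpectral} with $n=s$ and $n'=0$ gives $\mass(h)\leqslant R^{-1+4\eps+o(1)}$. As $\eps$ is arbitrary, $\mass(h)=R^{-1+o(1)}$.
\end{proof}

\subsection{Continuum limits and their non-triviality}

\begin{proof}[Proof of Theorem \ref{ThmField}]
We proceed in three steps.

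\smallskip
\textit{Step 1. The mass.} By Lemma \ref{LemReg} and the definition of $R$ we have $hR^3g(R)^{1/2}\asymp1$ as $h\to0$. So \eqref{EqField} gives $M(h)\leqslant Cg(R)^{1/2}\leqslant C\pi(R)$. Take $(s,\ell)$ as in Lemma \ref{LemScales}(a), with $n=R$ and with $\delta$ a small constant. Then $s\asymp\ell\asymp R$, and $Q\leqslant C$ by Theorem \ref{ThmNoLog}. Proposition \ref{PropDecay}, together with $G_h\leqslant G$ for $|u|\leqslant\ell$, gives
\begin{equation}\label{EqTail}
\sum_{|u|\geqslant tR}G_h(u)\leqslant C\,R^3g(R)\,e^{-ct}\qquad(t\geqslant0).
\end{equation}
Thus $\mass(h)\geqslant c/R$. If $\delta$ is small enough we also have $M(h)^2\leqslant g(6s)/2$, so
\begin{equation}\label{EqShort}
G_h(u)\geqslant\tfrac12\,g(6s)\geqslant c\,g(R)\qquad(|u|\leqslant2s).
\end{equation}
As $G_h(se_1)\leqslant g(s)\leqslant Cg(R)$, the bound \eqref{EqSpectral} with $n=n'=s$ gives $\mass(h)\leqslant C/R$.

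\smallskip
\textit{Step 2. Tightness and non-Gaussianity.} For a Schwartz function $f$, the Griffiths inequalities give
\[
\log\big\langle e^{\Phi_h(f)}\big\rangle_h\leqslant\log\big\langle e^{\Phi_h(|f|)}\big\rangle_h\leqslant h\,M\big((1+\|f\|_\infty)h\big)\sum_x|f(x/R)| .
\]
Let $1/R\leqslant\alpha\leqslant1$. We bound the magnetization by \eqref{EqField} with $n=\lfloor\alpha R\rfloor$ and use Lemma \ref{LemReg}. This gives
\begin{equation}\label{EqExp}
\log\big\langle e^{\Phi_h(f)}\big\rangle_h\leqslant C\Big(\alpha^{-3/2}+\alpha^{c}\big(1+\|f\|_\infty\big)\Big)\,R^{-3}\sum_x|f(x/R)| .
\end{equation}
With $\alpha=1$ we obtain tightness in $\mathcal S'(\bbR^3)$, exponential moments for every limit point $\Phi$, and the convergence of moments. Translation invariance and reflection positivity pass to the limit. Since $\alpha$ is arbitrary, \eqref{EqExp} also shows that $\log\bbE[e^{t\Phi(f)}]=o(t^2)$ as $t\to\infty$. But \eqref{EqShort} and $G_h\geqslant0$ show that $\Phi(f)$ has positive variance if $f\geqslant0$ and $f\neq0$. So $\Phi(f)$ is not Gaussian.

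\smallskip
\textit{Step 3. The gap.} Let $Y,Y'$ be bounded Lipschitz functions of finitely many variables $\Phi_h(f)$, with $f\in C_c^\infty(\bbR^3)$. By the FKG inequality \cite{Newman}, the absolute value of their covariance is at most $\sum_{x,x'}L_xL'_{x'}G_h(x-x')$. Here $L_x$ and $L'_x$ are their Lipschitz constants in $\sigma_x$, which are $O(h)$ and are supported on $O(R^3)$ sites. By \eqref{EqTail}, the covariance of $Y$ with the translate of $Y'$ by $te_1$ is at most $C_{Y,Y'}e^{-ct}$, uniformly in $h$. The same bound holds for $\Phi$. The rate $c$ does not depend on $Y$ and $Y'$, and such functions span a dense subspace of the Osterwalder--Schrader Hilbert space. So the Hamiltonian is at least $c$ on the orthogonal complement of the vacuum.
\end{proof}

\section{Boundary conditions and box crossing}\label{SectionBoundary}

We prove in this section the first half of Theorem \ref{ThmExponents}, and Theorem \ref{ThmRSW}. For $1\leqslant r<n$ collapse $\Lambda_r$ into one vertex and $\partial\Lambda_n$ into another one, and let $q(r,n)$ be the correlation of these two spins. It increases with $r$ and decreases with $n$. By the Edwards--Sokal coupling and the comparison between boundary conditions \cite{Grimmett},
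\begin{equation}\label{Eqq}
F(n)=\log\frac{1+q(n,2n)}{1-q(n,2n)},\qquad\qquad\frac{\pi(n)}{\pi(r)}\leqslant\phi^1_{\Lambda_n}[\Lambda_r\conn\partial\Lambda_n]\leqslant q(r,n).
\end{equation}

\subsection{Correlation across an annulus}

Consider the ferromagnets $H$ obtained from a critical box that contains the annulus $\{n\leqslant|z|\leqslant5n\}$ by collapsing some sets, each of which lies on one side of the annulus. Let $\lambda(n)$ be the smallest constant such that
\begin{equation}\label{EqLambda}
G_H(x,y)\leqslant\frac{\lambda(n)}{\pi(n)}\;\max_{2n\leqslant|u|\leqslant4n}G_{H\setminus y}(x,u)
\end{equation}
for all such $H$ and all vertices $x,y$ that lie off the annulus, on different sides of it.

\begin{lem}\label{LemLambda}
Under \eqref{Reg} and \eqref{Hyp} one has $\lambda(n)\leqslant C$ for $n$ large. If $\eta$ exists then $\lambda(n)\leqslant n^{o(1)}$.
\end{lem}

\begin{proof}
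Take $(s,\ell)$ adapted to $\pi(n)$, as in Lemma \ref{LemScales}. For $2n\leqslant|z|\leqslant4n$ we have $G_H(z,y)\leqslant\pi(n)$. Let $\alpha$ be the maximum in \eqref{EqLambda} divided by $\pi(n)G_H(x,y)$. For each block with $b^+\subset\{2n\leqslant|z|\leqslant4n\}$, Lemma \ref{LemBlock} and \eqref{EqGamma} give
\[
P(b)\leqslant\alpha+\tfrac14\max_{b'\sim b}P(b') .
\]
Starting from a block that meets $\partial\Lambda_{3n}$, this can be iterated $k=\lfloor n/(2\ell)\rfloor$ times, so $P(b)\leqslant\frac43\alpha+4^{-k}$. The tip has to visit one of these blocks, hence
\[
1\leqslant C\,(n/s)^2\big(\alpha+4^{-k}\big).
\]
The term $C(n/s)^24^{-k}$ is at most $1/2$ when $\delta$ is small in case (a) of Lemma \ref{LemScales}, and when $n$ is large in case (b). So $\lambda(n)\leqslant C(n/s)^2$, which proves both claims.
\end{proof}

\begin{prop}\label{Propq}
Under \eqref{Reg} and \eqref{Hyp} one has $q(r,n)\leqslant C\pi(n)/\pi(r)$ for all $1\leqslant r<n$. If $\eta$ exists, then $q(\lfloor n^{1-\eps}\rfloor,n)\to0$ for every $0<\eps<1$.
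\end{prop}

\begin{proof}
Let $L\geqslant8r$, and let $H$ be the graph that defines $q(r,6L)$. Apply \eqref{EqLambda} at scale $L$, with $x=\Lambda_r$ and $y=\partial\Lambda_{6L}$. This leaves the correlation of $\Lambda_r$ with a site $u$ of norm at least $2L$, in a box with free boundary. Apply \eqref{EqLambda} to it at scale $2r$, with $x=u$ and $y=\Lambda_r$. This leaves the correlation of two sites at distance at least $L$ in a subgraph of $\bbZ^3$, which is at most $g(L)$. Therefore
\[
q(r,6L)\leqslant\lambda(L)\,\lambda(2r)\;\frac{g(L)}{\pi(L)\,\pi(2r)} .
\]
Take $L=\lfloor n/6\rfloor$. If $\eta$ exists, Lemma \ref{LemLambda} and \eqref{EqKnown} bound the right hand side by $n^{-\eps\Delta+o(1)}$ for $r=\lfloor n^{1-\eps}\rfloor$. Under \eqref{Reg} and \eqref{Hyp}, Lemmas \ref{LemLambda} and \ref{LemReg} give the claim when $r$ is large and $n\geqslant48r$. It extends to small $r$ by monotonicity. In the remaining cases $\pi(n)/\pi(r)\geqslant c$, and we use $q\leqslant1$.
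\end{proof}

\subsection{The interface free energy}

We first pass from annuli of large modulus to the annulus that defines $F$.

\begin{lem}\label{LemF}
If $1\leqslant r<\lfloor n/4\rfloor$ and $q(r,\lfloor n/4\rfloor)\leqslant1/2$, then $F(n)\leqslant C(n/r)^2$.
\end{lem}

\begin{proof}
In the FK model on the graph that defines $q(n,2n)$, this number is the probability that the two collapsed vertices are connected. Cover $\partial\Lambda_{\lfloor3n/2\rfloor}$ by at most $C(n/r)^2$ boxes $\Lambda_r(z)$ centred on it. Each event $\{\Lambda_r(z)\conn\partial\Lambda_{\lfloor n/4\rfloor}(z)\}$ has probability at most $1/2$, by \eqref{Eqq} and the comparison between boundary conditions. If none of them occurs, the two vertices are not connected. The FKG inequality gives $1-q(n,2n)\geqslant2^{-C(n/r)^2}$.
\end{proof}

\begin{proof}[Proof of the estimate on $F$ in Theorem \ref{ThmExponents}]
Proposition \ref{Propq} and Lemma \ref{LemF} give $F(n)\leqslant Cn^{2\eps}$ for every $\eps$ and for $n$ large. By \eqref{Eqq} and \eqref{EqKnown} we also have $F(n)\geqslant\pi(2n)/\pi(n)=n^{o(1)}$.
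\end{proof}

\begin{lem}\label{LemDensity}
The laws of $(\sigma_x)_{x\in\Lambda_n}$ under two boundary conditions on $\partial\Lambda_{2n}$ have a relative density between $e^{-4F(n)}$ and $e^{4F(n)}$.
\end{lem}

\begin{proof}
Let $W(\sigma,\tau)$ be the logarithm of the partition function of the annulus, with spins $\sigma$ on $\partial\Lambda_n$ and $\tau$ on $\partial\Lambda_{2n}$. This function is supermodular, because the FKG lattice condition is preserved by taking marginals \cite{KarlinRinott}. Hence
\[
I(\sigma,\tau)=W(\sigma,\tau)-W(\sigma,-)-W(-,\tau)+W(-,-)
\]
is non-decreasing in both arguments, and it lies between $0$ and $I(+,+)=2F(n)$. The law under $\tau$ is proportional to $e^{I(\cdot,\tau)}$ times the law under the minus boundary condition. So the density between these two laws lies between $e^{-2F(n)}$ and $e^{2F(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmRSW}]
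Suppose that $F$ is bounded, and set $S=\sum_{x\in\Lambda_n}\sigma_x$. By Lemma \ref{LemDensity}
\[
|\Lambda_n|\,\pi(3n)\leqslant\langle S\rangle^+_{\Lambda_{2n}}\leqslant C\big\langle|S|\big\rangle_0\leqslant C\big(|\Lambda_n|\,\chi(2n)\big)^{1/2}.
\]
With \eqref{Reg} and Lemma \ref{LemReg} this gives \eqref{Hyp}, for some constant $A$.

Conversely, suppose that \eqref{Hyp} holds. Item (c) follows from \eqref{Eqq} and Proposition \ref{Propq}. That proposition and Lemma \ref{LemReg} also give $q(r,n)\leqslant C(r/n)^{1/2}$. So Lemma \ref{LemF} applies with $r=\lfloor cn\rfloor$ for $n$ large, and $F$ is bounded. Item (a) follows from Lemma \ref{LemDensity}.

Let $E=\{\Lambda_n\conn\partial\Lambda_{2n}\}$. The upper bound in (b) holds because $\phi^\xi_{\Lambda_{4n}}[E]\leqslant q(n,2n)\leqslant1-e^{-F(n)}$. For the lower bound let $E'=\{\Lambda_{2n}\nconn\partial\Lambda_{4n}\}$. On $E'$, given the cluster of $\partial\Lambda_{4n}$, the other edges follow a free FK measure on a subgraph of $\Lambda_{4n}$ that contains $\Lambda_{2n}$. Moreover $E'$ has probability at least $1-q(2n,4n)$ given the edges of $\Lambda_{2n}$. Therefore
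\[
\phi^\xi_{\Lambda_{4n}}[E]\geqslant\phi^0_{\Lambda_{4n}}[E]\geqslant\phi^1_{\Lambda_{4n}}[E\cap E']\geqslant e^{-F(2n)}\,\phi^1_{\Lambda_{4n}}[E]\geqslant e^{-F(2n)}\,\frac{\pi(4n)}{\pi(n)}\geqslant c .\qedhere
\]
\end{proof}

\section{Removing the logarithm}\label{SectionLog}

This section is devoted to the proof of Theorem \ref{ThmNoLog}. We assume \eqref{Reg} and \eqref{Hyp} throughout.

\subsection{A road map}

We argue by induction on $n$. We need a lower bound on the ratio $G_H(x,u)/G_H(x,y)$, which is a supermartingale along the exploration. On its way to $\Lambda_n$ the tip comes near a block of much smaller size $s$ that it is likely to visit. By the induction hypothesis the tip is then correlated with every site of that block, and these sites are correlated with $u$. This gives the bound that we want, but with the loss of a constant factor.

To make up for the loss we repeat the argument $N$ times and show that the contributions add up. After each use we delete a random set of edges, called an \textsl{obstacle}. It lowers the supermartingale by the contribution just found, and it rarely stops the exploration. Since the supermartingale stays non-negative, its initial value is at least the sum of the $N$ contributions. Each obstacle is placed at a scale much smaller than the next one, so that it does not interfere with the later steps.

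\subsection{Obstacles}

Let $(H,v)$ be a state with $v\neq y$ and $G_H(v,y)>0$. Let $S$ be a random set that contains each vertex $z\notin\{v,y\}$ independently, with probability $t_z$. Independently of $S$, sample two currents with law $\bfP_H^{vy,\emptyset}$, and let $\mcO$ be the set of vertices that are connected to $S$ in their sum. If $v\in\mcO$ we say that the exploration is \textsl{killed}. Otherwise it \textsl{survives}, and its new state is $(H\setminus\mcO,v)$. In the next lemma all the random variables are set to $0$ when the exploration is killed.

\begin{lem}\label{LemObstacle}
Let $u\neq v$, and write $a=G_H(v,y)$, $f=G_H(v,\cdot)$ and $\psi=G_H(\cdot,u)$.
\begin{enumerate}
\item[(a)] The exploration is killed with probability at most $a^{-1}\sum_zt_zf(z)G_H(z,y)$.
\item[(b)] For every set $k\not\ni v$ one has $\bbP[\mcO=k]\leqslant\bfP_H^{\emptyset,\emptyset}[\mcO=k,\;y\notin\mcO]$.
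\item[(c)] For every vertex $z'$ one has $\bbE\big[\psi(z')-G_{H\setminus\mcO}(z',u)\big]\leqslant\sum_zt_z\,G_H(z',z)\,\psi(z)$.
\item[(d)] One has
\[
a\;\bbE\Big[\frac{G_{H\setminus\mcO}(v,u)}{G_{H\setminus\mcO}(v,y)}\Big]\leqslant f(u)-\sum_zt_zf(z)\psi(z)+\sum_{z\neq z'}t_zf(z)\,G_H(z,z')\,t_{z'}\psi(z') .
\]
\item[(e)] For every set $U$ one has $\bbE\big[\bbP^v_{H\setminus\mcO}[\text{the tip avoids }U]\big]\leqslant\bbP^v_H[\text{the tip avoids }U]$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (a) follows from \eqref{EqFirst} and a union bound. By \eqref{EqCluster}, for $k\not\ni v$,
\[
\bbP[\mcO=k]=\frac{G_{H\setminus k}(v,y)}{a}\;\bfP_H^{\emptyset,\emptyset}[\mcO=k].
\]
The ratio is at most $1$ and vanishes if $y\in k$, which gives (b). In the same way, for $z'\neq u$,
\[
\bfE_H^{\emptyset,\emptyset}\big[G_{H\setminus\mcO}(z',u)\big]=\psi(z')\,\big(1-\bfP_H^{z'u,\emptyset}[z'\conn S]\big).
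\]
Item (c) follows from this identity, (b), \eqref{EqFirst} and a union bound. It is trivial for $z'=u$. The left hand side of (d) is at most $\bfE_H^{\emptyset,\emptyset}[G_{H\setminus\mcO}(v,u)]$. So (d) follows from the same identity with $z'=v$, the Bonferroni inequality, \eqref{EqFirst} and Lemma \ref{LemSecond}.

Last, given $\mcO=k\not\ni v$, the first current restricted to $H\setminus k$ has law $\bfP^{vy}_{H\setminus k}$. It vanishes on the edges between $k$ and its complement. So its explorations in $H$ and in $H\setminus k$ visit the same vertices. This gives (e).
\end{proof}

\subsection{The induction on scales}

\begin{proof}[Proof of Theorem \ref{ThmNoLog}]
By Lemma \ref{LemReg} we can fix $K\geqslant4$ such that $\pi((K-3)n)^2\leqslant\frac12g(18n)$ for all $n$. For the pairs $(s,Ks)$ the number $p=\frac14(3K)^{-3}$ does not depend on $s$, and $\Theta(s,Ks)$ is finite by Corollary \ref{CorLog}.

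We will choose an integer $N$, a small $\delta>0$, an integer $n_0$ and the constant $\kappa$, in this order. The constants $c,C,c_0$ below depend on none of them. We take $\kappa$ large enough for the theorem to hold for $n\leqslant n_0$. Let $n>n_0$ and assume that it holds at all smaller scales. Let $H,x,u,\mb$ be as in Definition \ref{DefTheta} for the pair $(n,Kn)$, so the tip visits $\Lambda_n$ with probability at least $p$. We must show that
\[
\theta:=\frac{\mb}{g(n)}\,\frac{G_H(x,u)}{G_H(x,y)}\geqslant\frac1\kappa ,
\]
and we suppose that this is false. Set $\psi_*=\frac14g(18n)$, so $\psi_*\asymp g(n)$. By Lemma \ref{LemBox} and the choice of $K$,
\begin{equation}\label{EqTwoSided}
2\psi_*\leqslant G_H(z,z')\leqslant G(z-z')+2g(n)\qquad(z,z'\in\Lambda_{3n}).
\end{equation}
The upper bound also holds for every subgraph $H'$ of $H$. To measure how much of the lower bound is lost in $H'$, we set
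\[
\mcE(H')=\sum_{z\in\Lambda_{3n}}\big(G_H(z,u)-G_{H'}(z,u)\big).
\]
We also set $\varrho(H',v)=G_{H'}(v,u)/G_{H'}(v,y)$.

\smallskip
\textit{Step 1. The process.} Let $w=\lfloor n/N\rfloor$, and for $1\leqslant j\leqslant N$ let
\[
r_j=3n-(2j-1)w,\qquad\delta_N=\delta,\qquad\delta_{j-1}=\delta_j^4,\qquad s_j=\lfloor\delta_jn\rfloor .
\]
Note that $r_j>n$. We take $\delta$ small and $n_0$ large, so that $s_j\geqslant1$ and $Ks_j<w/4$ for all $j$.

The process starts from $(H,x)$ and has $N$ stages. At the start of stage $j$ the current graph will be cubic on $\Lambda_{r_j+w}$, with the tip outside $\Lambda_{r_j+w-1}$. This is true for $j=1$. In stage $j$ we use the blocks associated with the pair $(s_j,Ks_j)$. A block $b$ is \textsl{central} if $\big||z_b|-r_j\big|\leqslant w/2$. It is \textsl{good} for a state $(H',v)$ if it is central, $H'$ is cubic on $b^+$, $v\notin\Lambda_{Ks_j-1}(z_b)$, and
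\[
\bbP^v_{H'}[\text{the tip visits }b]\geqslant p .
\]
Run the exploration until the tip is in $\Lambda_{r_j}\cup\{y\}$ or some block is good. If the tip is $y$, the process stops and we say that it \textsl{escapes}. If the tip is in $\Lambda_{r_j}$, it stops with a \textsl{failure of type 1}. Otherwise let $(H',v)$ be the current state and choose a good block $b$. If $\mcE(H')>\frac12|b|\psi_*$, the process stops with a \textsl{failure of type 2}.

In the remaining case we insert an obstacle. Write $a=G_{H'}(v,y)$, $f=G_{H'}(v,\cdot)$ and $\psi=G_{H'}(\cdot,u)$. By \eqref{EqTwoSided} and the bound on $\mcE(H')$, the set $b_*=\{z\in b:\psi(z)\geqslant\psi_*\}$ contains at least half of $b$. As $b$ is good and $\mb^2\leqslant g(n)\leqslant g(s_j)$, the induction hypothesis gives
\[
f(z)\geqslant f_*:=\frac{a\,g(s_j)}{\kappa\,\mb}\qquad(z\in b).
\]
Let $\Xi=\chi(2s_j)+2|b|g(s_j)$. Then $1\leqslant\Xi\asymp|b|g(s_j)$, and $\sum_{z'\in b}G_{H'}(z,z')\leqslant\Xi$ for $z\in b$, by \eqref{EqTwoSided}. We use the probabilities
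\[
t_z=\frac1{2\Xi}\,\frac{f_*\,\psi_*}{f(z)\,\psi(z)}\quad(z\in b_*),\qquad\qquad t_z=0\quad(z\notin b_*).
\]
They satisfy
\begin{equation}\label{Eqt}
t_z\leqslant\frac1{2\Xi},\qquad t_zf(z)\leqslant\frac{f_*}{2\Xi},\qquad t_z\psi(z)\leqslant\frac{\psi_*}{2\Xi}.
\end{equation}
If the exploration is killed, the process stops with a \textsl{failure of type 3}. If it survives but $\mcO\not\subset\Lambda_{s_j+d}(z_b)$, where $d=\lfloor w/4\rfloor$, the process stops with a \textsl{failure of type 4}. Otherwise stage $j$ is complete. So far neither the tips nor the obstacles have met $\Lambda_{r_j-w}$, and $r_j-w=r_{j+1}+w$, so the next stage can start.

\smallskip
\textit{Step 2. The gain at each obstacle.} Set $\varrho=0$ when the exploration is killed. By Lemma \ref{LemObstacle}(d) and \eqref{Eqt}, inserting an obstacle lowers the conditional expectation of $\varrho$ by at least
\[
\frac1a\Big(\frac{|b_*|f_*\psi_*}{2\Xi}-\frac{|b_*|f_*\psi_*}{4\Xi}\Big)\geqslant\frac{|b|\,g(s_j)}{8\Xi}\,\frac{\psi_*}{\kappa\,\mb}\geqslant c_0\,\frac{g(n)}{\kappa\,\mb} .
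\]
Between two obstacles $\varrho$ is a supermartingale. It is non-negative and starts from $\theta g(n)/\mb$. Hence
\begin{equation}\label{EqGain}
\kappa\,\theta\geqslant c_0\,N\;\bbP[\text{all $N$ stages are completed}].
\end{equation}
We fix $N=\lceil2/(c_0p)\rceil$.

\smallskip
\textit{Step 3. Escape.} Consider the probability that an exploration started from the current state, without further obstacles, avoids $\Lambda_n$. It is a martingale between two obstacles, and by Lemma \ref{LemObstacle}(e) it is a supermartingale along the whole process. It starts from at most $1-p$ and equals $1$ on escape. So the process escapes with probability at most $1-p$.

\smallskip
\textit{Step 4. Failures.} We bound the probability of each type of failure at stage $j$.

\textit{Type 1.} Let $P_j(b)$ be the probability that the tip visits $b$ during stage $j$. To visit a central block $b$, the tip must first visit $b^+$ at a time when the exploration goes on. At the first such visit the graph is cubic on $b^+$ and the tip is on the boundary of $b^+$, but $b$ is not good. So the conditional probability of visiting $b$ is less than $p$, and
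\[
P_j(b)\leqslant p\sum_{b'\sim b}P_j(b')\leqslant\tfrac14\max_{b'\sim b}P_j(b').
\]
Starting from a block that meets $\partial\Lambda_{r_j}$, this can be iterated $\lfloor w/(4Ks_j)\rfloor$ times. The probability of this failure is thus at most $C\delta_j^{-2}\,4^{-c/(N\delta_j)}$.

\textit{Type 2.} Apply Lemma \ref{LemShadow}, with $H^\circ=H$, to the state at the start of a stage. Since $\varrho$ is a supermartingale, the exploration during that stage increases $\mcE$ in expectation by at most
\[
\varrho(H,x)\,|\Lambda_{3n}|\,\mb\leqslant C\,\theta\,n^3g(n).
\]
By Lemma \ref{LemObstacle}(c), \eqref{Eqt}, \eqref{EqTwoSided} and Lemma \ref{LemReg}, the obstacle of stage $i$ increases $\mcE$ in expectation by at most
\[
\frac{|b|\,\psi_*}{2\Xi}\,\big(\chi(6n)+2|\Lambda_{3n}|g(n)\big)\leqslant C\,\frac{g(n)}{g(s_i)}\,n^3g(n)\leqslant C\,\delta_i\,n^3g(n).
\]
Only the obstacles with $i<j$ have been inserted when the test of stage $j$ is made, and $\sum_{i<j}\delta_i\leqslant2\delta_j^4$. The threshold of that test is at least $c\,\delta_j^3n^3g(n)$. By the Markov inequality and $\theta<1/\kappa$, the probability of this failure is at most $C\big(\delta_j+N\delta_j^{-3}/\kappa\big)$.

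\textit{Type 3.} By Lemma \ref{LemObstacle}(a) and \eqref{Eqt}, the probability is at most $|b|f_*\mb/(2\Xi a)\leqslant C/\kappa$.

\textit{Type 4.} By Lemma \ref{LemObstacle}(b), Lemma \ref{LemArm} and \eqref{Eqt}, the probability is at most
\[
\frac{|b|}{2\Xi}\,\pi(d)^2\leqslant C\,\frac{g(d)}{g(s_j)}\leqslant CN\delta_j .
\]

\smallskip
\textit{Step 5. Conclusion.} Sum these four bounds over the $N$ stages. Choose $\delta$ so that the terms without $\kappa$ add up to at most $p/4$. Then choose $n_0$ as required in Step 1, and take $\kappa$ large enough for the other terms to add up to at most $p/4$. With Step 3, all the stages are completed with probability at least $p/2$. Then \eqref{EqGain} gives $\kappa\theta\geqslant1$, a contradiction.
\end{proof}

\appendix

\section{Correlation inequalities and random currents}\label{Appendix}

\subsection{Correlation inequalities}

By the Griffiths inequalities, correlations are non-negative, and they are non-decreasing in the couplings and in non-negative fields. Collapsing a set amounts to adding infinite couplings. By the GHS inequality \cite{GHS}, truncated two-point functions are non-increasing in non-negative fields. In particular
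\begin{equation}\label{EqGHS}
G_H(z,z')\leqslant G_{H\setminus y}(z,z')+G_H(z,y)\,G_H(z',y).
\end{equation}
On $\bbZ^3$ the function $g$ is non-increasing, and for $1\leqslant s\leqslant n$
\begin{equation}\label{EqMMS}
g(3|x|)\leqslant G(x)\leqslant g(|x|),\qquad\quad \frac c{n^2}\leqslant g(n)\leqslant\frac Cn,\qquad\quad\frac{\chi(n)}{n^2}\leqslant C\,\frac{\chi(s)}{s^2}.
\end{equation}
These are the Messager--Miracle-Sol\'e inequalities, the Simon and infrared bounds, and the sliding-scale infrared bound. See \cite[Section 5]{ADC} for all of them.

\begin{lem}\label{LemBox}
If $H$ is cubic on $\Lambda_\ell$ and $z,z'\in\Lambda_{\ell-d}$ with $d\geqslant1$, then
\[
G(z-z')-\pi(d)^2\leqslant G_H(z,z')\leqslant G(z-z')+\pi(d)^2+G_H(z,y)\,G_H(z',y).
\]
\end{lem}

\begin{proof}
Both $G(z-z')$ and $G_{H\setminus y}(z,z')$ lie between the two-point functions of $\Lambda_{\ell-1}$ with free and with plus boundary conditions. These differ by at most $\pi(d)^2$, by the GHS inequality. Conclude with $G_{H\setminus y}\leqslant G_H$ and \eqref{EqGHS}.
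\end{proof}

\begin{lem}\label{LemReg}
Under \eqref{Reg} one has $\chi(n)\asymp n^3g(n)$, and for $1\leqslant s\leqslant n$
\[
c\,(s/n)^3g(s)\leqslant g(n)\leqslant C\,(s/n)\,g(s),\qquad\qquad\chi(s)\leqslant C\,(s/n)^c\,\chi(n).
\]
If \eqref{Hyp} holds as well, then $\pi(n)^2\asymp g(n)$.
\end{lem}

\begin{proof}
We have $\chi(n)\geqslant|\Lambda_{\lfloor n/3\rfloor}|\,g(n)$ by \eqref{EqMMS}, whence the first claim. The two bounds on $g(n)$ then follow from $\chi(s)\leqslant\chi(n)\leqslant C(n/s)^2\chi(s)$. Next, $\chi(2n)-\chi(n)\geqslant cn^3g(6n)\geqslant c\chi(n)$, and iterating this gives the bound on $\chi(s)$. Last, $\pi(n)^2\geqslant g(2n)\geqslant cg(n)$.
\end{proof}

\subsection{Random currents}

A current on $H$ is a function $\bfn$ from the edges to the non-negative integers. Its weight is $w(\bfn)=\prod_eJ_e^{\bfn_e}/\bfn_e!$, and its set of sources $\partial\bfn$ is the set of vertices of odd total degree. The total weight of the currents with sources $B$, divided by that of the currents without sources, is $\langle\sigma_B\rangle_H$. We denote by $\bfP^B_H$ the corresponding probability measure and set $\bfP^{B,B'}_H=\bfP_H^B\otimes\bfP_H^{B'}$. We write $xz$ for $\{x\}\triangle\{z\}$. For a pair of currents, connections use the edges on which their sum is positive.

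We use the switching lemma \cite{GHS,Aiz} for nested graphs, as in \cite{ADS}. Let $\bfn_1$ range over the currents on $H$, and $\bfn_2$ over the currents on a subgraph $H'$. Then
\begin{equation}\label{EqSwitch}
\sum_{\partial\bfn_1=B,\;\partial\bfn_2=B'}w(\bfn_1)\,w(\bfn_2)\;\mathbf 1\big[x\conn z\text{ in }(\bfn_1+\bfn_2)|_{H'}\big]\;\Psi(\bfn_1+\bfn_2)
\end{equation}
is unchanged when $(B,B')$ is replaced by $(B\triangle xz,B'\triangle xz)$, for any function $\Psi$. The proof exchanges the two currents along a path from $x$ to $z$ in $H'$, chosen as a function of their sum. In particular
\begin{equation}\label{EqFirst}
G_H(x,u)\;\bfP_H^{xu,\emptyset}[x\conn z]=G_H(x,z)\,G_H(z,u).
\end{equation}

Let $\mcC$ be the set of vertices that are connected to a given set in the sum of two currents. The event $\{\mcC=k\}$ only involves the edges that meet $k$, and both currents vanish on the edges that leave $k$. Hence, if $B$ and $B'$ are disjoint from $k$,
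\begin{equation}\label{EqCluster}
\bfP_H^{B,B'}[\mcC=k]=\frac{\langle\sigma_B\rangle_{H\setminus k}\,\langle\sigma_{B'}\rangle_{H\setminus k}}{\langle\sigma_B\rangle_H\,\langle\sigma_{B'}\rangle_H}\;\bfP_H^{\emptyset,\emptyset}[\mcC=k],
\end{equation}
and given this event the currents on $H\setminus k$ have law $\bfP^{B,B'}_{H\setminus k}$.

The next bound is from \cite[Appendix A]{ADC}. We recall its proof because we need it on general graphs.

\begin{lem}\label{LemSecond}
One has
\[
G_H(x,u)\,\bfP_H^{xu,\emptyset}[x\conn z,\,x\conn z']\leqslant G_H(x,z)G_H(z,z')G_H(z',u)+G_H(x,z')G_H(z',z)G_H(z,u).
\]
\end{lem}

\begin{proof}
By switching, the left hand side equals $G_H(x,z)G_H(z,u)\,\bfP_H^{xz,zu}[z\conn z']$. Let $\mcC$ be the cluster of $z'$ and set
\[
\alpha=\mathbf 1_{z\notin\mcC}\,\frac{G_{H\setminus\mcC}(x,z)}{G_H(x,z)},\qquad\alpha'=\mathbf 1_{z\notin\mcC}\,\frac{G_{H\setminus\mcC}(z,u)}{G_H(z,u)} .
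\]
Both take their values in $[0,1]$. By \eqref{EqCluster},
\[
\bfP_H^{xz,zu}[z\conn z']=\bfE_H^{\emptyset,\emptyset}[1-\alpha\alpha']\leqslant\bfE_H^{\emptyset,\emptyset}[1-\alpha]+\bfE_H^{\emptyset,\emptyset}[1-\alpha']=\bfP_H^{xz,\emptyset}[z\conn z']+\bfP_H^{zu,\emptyset}[z\conn z'].
\]
Conclude with \eqref{EqFirst}.
\end{proof}

\begin{lem}\label{LemArm}
If $H$ is a subgraph of a ferromagnet that is cubic on $\Lambda_d(z)$, then
\[
\bfP_H^{\emptyset,\emptyset}\big[z\conn\partial\Lambda_d(z),\;z\nconn y\big]\leqslant\pi(d)^2 .
\]
\end{lem}

\begin{proof}
By conditioning on the cluster of $y$ we may assume that $y$ is isolated. Let $k\subset\Lambda_{d-1}(z)$. The probability that the cluster of $z$ equals $k$ is the product of a factor that only depends on the edges inside $k$, and of
\[
\Big\langle\exp\Big(\sum_{e=vv'\text{ meets }k}J_e\,\sigma_v\sigma_{v'}\Big)\Big\rangle_{H\setminus k}^{-2}.
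\]
By the Griffiths inequalities this quantity decreases when $\partial\Lambda_d(z)$ is collapsed. So collapsing increases the probability that $z$ is connected to $\partial\Lambda_d(z)$. In the collapsed graph, \eqref{EqFirst} with $x=u$ shows that this probability is the square of the correlation between $z$ and the collapsed vertex. That correlation is at most $\pi(d)$.
\end{proof}

\end{document}
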